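\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\bn}{\mathbf n}
\newcommand{\bk}{\mathbf k}
\newcommand{\bd}{\mathbf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tch}{\mathsf t}
\newcommand{\CG}{C_{\rm GPS}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
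\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks[2]

\begin{document}
\title{The critical temperature shift for trapped dilute Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the leading shift of the critical temperature of a three-dimensional Bose gas in a harmonic trap. The repulsive finite-range interaction is fixed and may have a hard core, and the thermodynamic limit is taken before the dilute limit. If $a$ is the scattering length and $\lambda_0$ the thermal wavelength at the ideal-gas critical temperature $T_0$, then
\[
 T_c/T_0=1-(\CG+o(1))\,a/\lambda_0,\qquad \CG=3.426\ldots,
\]
as predicted by Giorgini, Pitaevskii and Stringari in 1996. We prove both sides of the transition. Outside a window of relative width $o(a/\lambda_0)$, there is Bose--Einstein condensation at every lower positive temperature, and correlations decay exponentially at every higher temperature.
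\end{abstract}

\section{Introduction}

We study how a repulsive interaction moves the temperature of Bose--Einstein condensation (BEC). For the homogeneous gas, Nam, Nguyen, Stuhl and Suhov~\cite{NNSS} recently sharpened the upper bound of Seiringer and Ueltschi~\cite{SU}. As they point out, such a bound leaves open the existence of a condensed phase, the sign of the shift, and its order. We answer these three questions, and identify the coefficient, for the gas in a harmonic trap. This is the geometry in which the shift has been measured.

\subsection{The setting}

Let $U:\RR^3\to[0,\infty]$ be even, compactly supported, continuous where it is finite, and bounded below by a positive constant near the origin. Singular potentials are understood as monotone limits of $\min\{U,\ell\}$, so hard spheres are included. The scattering length $a>0$ is given by
\[
 8\pi a=\inf_{\psi\in H^1(\RR^3)}\int_{\RR^3}\bigl(2|\nabla\psi|^2+U|1-\psi|^2\bigr)\,dx .
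\]
Fix a real matrix $\mathsf A$ of determinant one, which describes the shape of the trap. In units $\hbar=2m=k_B=1$, the Hamiltonian on $L^2(\RR^3)^{\otimes_s n}$ is
\begin{equation}
 H_n=\sum_{i=1}^n\Bigl(-\Delta_i+\frac{\Omega^2}4|\mathsf Ax_i|^2\Bigr)+\sum_{i<j}U(x_i-x_j).
\end{equation}
The grand-canonical Gibbs state at temperature $T$ exists for every chemical potential, and its mean particle number increases continuously from $0$ to $\infty$. Let $\gamma_{N,T}$ be the one-particle density matrix of the state with mean particle number $N$.

The thermodynamic limit is $N\to\infty$, $\Omega\to0$, with $U$, $T$ and the ideal-gas critical temperature
\begin{equation}
 T_0=\Omega\,(N/\zeta(3))^{1/3}
\end{equation}
fixed. Following Penrose and Onsager~\cite{PO}, we put
\[
 T_c=\sup\Bigl\{T:\ \limsup_{N\to\infty}N^{-1}\|\gamma_{N,T}\|>0\Bigr\}.
\]
The gas is dilute when $\xi=a/\lambda_0$ is small, where $\lambda_0=\sqrt{4\pi/T_0}$.

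\subsection{Main results}

Using mean-field theory, Giorgini, Pitaevskii and Stringari~\cite{GPS} predicted that $T_c/T_0-1\sim-\CG\,\xi$, where
\begin{equation}\label{CG}
 \CG=\frac{4\,(\zeta(2)\zeta(3/2)-\Sigma)}{3\zeta(3)}=3.426\ldots,\qquad
 \Sigma=\sum_{i,j\ge1}\frac1{i^{1/2}j^{3/2}(i+j)^{3/2}}.
\end{equation}
Arnold and Tom\'a\v sik~\cite{AT} computed the next order in effective field theory, in the same thermodynamic limit. The first-order law agrees with the experiments~\cite{Ger,Smi}.

On the rigorous side, Deuchert, Seiringer and Yngvason~\cite{DSY} proved BEC in a trap in the Gross--Pitaevskii scaling, where $\xi\to0$ with $N$ and the shift disappears. Deuchert and Seiringer~\cite{DS} proved a negative shift in a semiclassical mean-field limit, where the potential has strength $1/N$ and a range comparable to the whole cloud. For a fixed potential, the bounds in~\cite{SU,NNSS} rest on the decay of correlations at negative chemical potential. In a trap this criterion gives a bound of the wrong sign, because the critical chemical potential is positive. The recent preprints~\cite{OAI} prove BEC for the homogeneous hard-sphere gas in the thermodynamic limit, in the ground state and at a small positive temperature. They do not locate the transition.

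\begin{theorem}[Critical-temperature shift]\label{theo-main}
For every $\eta>0$ there is $\xi_0>0$ such that the following holds for $0<\xi<\xi_0$.
\begin{enumerate}
\item[(i)] If $T\ge T_0\,[1-(\CG-\eta)\xi]$, there are $A,B>0$ such that, for all large $N$,
\[
 0\le\gamma_{N,T}(x,y)\le Be^{-A|x-y|},\qquad x,y\in\RR^3.
\]
\item[(ii)] If $0<T\le T_0\,[1-(\CG+\eta)\xi]$, then $\liminf_{N\to\infty}N^{-1}\|\gamma_{N,T}\|>0$.
\end{enumerate}
Consequently,
\begin{equation}\label{main-limit}
 \lim_{\xi\downarrow0}\frac{T_c/T_0-1}{\xi}=-\CG .
\end{equation}
\end{theorem}

The proof also shows that the critical chemical potential satisfies $\mu_c/T=(4\zeta(3/2)+o(1))\,a/\lambda$, with $\lambda=\sqrt{4\pi/T}$. We obtain no rate in~\eqref{main-limit}, and our lower bound on the condensate fraction is not sharp. The theorem does not decide the sign of the homogeneous shift. That shift is expected to be positive and to come from critical fluctuations~\cite{Baym}, which in a trap should enter only at second order~\cite{AT}.

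\subsection{The strategy}

Let $\rho_c$ be the critical density of the ideal gas. In the Feynman--Kac representation, a long path is killed at rate $8\pi a\rho_c$ by the short loops around it, and at the same rate by its own past. These are the direct and exchange terms. The proof shows that long paths survive when the chemical potential exceeds the sum $16\pi a\rho_c$, and die out when it is smaller.

Section~\ref{sec-paths} computes the two rates, using the finite-time scattering length of~\cite{SU} and the time slicing of~\cite{NNSS}. Section~\ref{sec-normal} deduces exponential decay below the threshold.

At positive chemical potential there is no ideal gas to compare with. In Section~\ref{sec-density} we bound the density directly, uniformly over a class of small external fields. This uniformity yields exponential moments, bounds on all correlation functions in the spirit of Ruelle~\cite{Rue}, and the particle number to first order in $a$.

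Section~\ref{sec-excess} shows that above the threshold the density exceeds $\rho_c$ by a fixed amount. Otherwise one could insert a long confined path whose weight contradicts the density bound.

Section~\ref{sec-order} turns this excess into condensation. We cut pieces out of the long loops and reconnect them along a random route between two distant cells, which creates an open path. The plan of averaging such a change over routes, detouring around bad cells, and paying in a second moment only where two routes meet is that of~\cite{OAI}. It builds on the unpredictable paths of~\cite{BPP,HM} and their use in~\cite{AMMSS,GS}. Near $T_c$ a thermal volume contains only a bounded number of particles, so we move pieces that wind many times around the time circle. We reduce their reconnection exactly to a model of integer tables. Section~\ref{sec-temperature} completes the proof of Theorem~\ref{theo-main}.

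\section{Path estimates}\label{sec-paths}

We measure lengths in units of $T^{-1/2}$ and energies in units of $T$. The rescaled potential, again denoted by $U$, has scattering length $\eps=a\sqrt T$ and range at most $C\eps$, and
\begin{equation}\label{core}
 U(x)\ge c\eps^{-2}\one(|x|\le c\eps).
\end{equation}
With $L=T/\Omega$, the chemical potential $\mu_0$ and the trap combine to
\[
 \mu(x)=\mu_0-|v(x)|^2,\qquad v(x)=\mathsf Ax/(2L).
\]
We shall use the elementary bound
\begin{equation}\label{mu-bound}
 \mu(x)\le\mu_0-\tfrac12|v(y)|^2+C|x-y|^2/L^2
\end{equation}
and the notation
\[
 G_t(x)=(4\pi t)^{-3/2}e^{-|x|^2/(4t)},\quad q_j=G_j(0),\quad
 \rho_c=\sum_{j\ge1}q_j,\quad g=8\pi\eps .
\]
Until Section~\ref{sec-temperature}, all statements hold for $\eps$ small, $\mu_0\le\bar\mu$, and $L\ge L_0(\eps,\bar\mu)$, where $\bar\mu$ is arbitrary. The smallness of $\eps$ and the constants $c,C$ may depend on $U$, $\mathsf A$ and on fixed parameters, but not on $L$, $\mu_0$ or $\bar\mu$. The constants do not depend on $\eps$. The symbol $o(1)$ refers to $L\to\infty$ followed by $\eps\to0$, and $O(\eps^\infty)$ means smaller than every power of $\eps$.

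\subsection{Feynman--Kac representation}

Let $P_x,E_x$ refer to Brownian motion with generator $\Delta$, and let $W^t_{xy}$ be the bridge measure of mass $G_t(x-y)$. A \emph{leg} is a path of duration one. A path of integer length $k$ consists of $k$ legs. For two legs put $V(\omega,\omega')=\int_0^1U(\omega_t-\omega'_t)\,dt$, and write $V_I$ if the integral is restricted to $I$.

For families of paths $\zeta$ and $\cC$, let $V(\cC)$ be the sum of $V$ over pairs of distinct legs of $\cC$, and $V(\zeta,\cC)$ the sum over pairs with one leg from each family. Put
\[
 V(\zeta|\cC)=V(\zeta)+V(\zeta,\cC),\qquad w(\zeta)=\exp\int\mu(\zeta_t)\,dt,\qquad
 \nu=\sum_{j\ge1}\frac1j\,dx\,W^j_{xx}.
\]
The Gibbs state is represented by the probability measure
\[
 \PP(d\cC)=\frac1Z\sum_{n\ge0}\frac1{n!}\,e^{-V(\cC)}\prod_{i=1}^nw(\ell_i)\,\nu(d\ell_i)
\]
on families of loops $\cC=\{\ell_1,\dots,\ell_n\}$; see~\cite{Gin,SU}. The \emph{particles} are the initial points of the legs. They form a set $X$, on which following a leg defines a permutation $\pi$. We write $X(h)=\sum_{x\in X}h(x)$. For $x,y\in(\RR^3)^r$, the measure with $r$ open paths is
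\[
 \QQ_{x,y}=\sum_{\sigma\in S_r}e^{-V(\zeta_1,\dots,\zeta_r|\cC)}
 \prod_{i=1}^r\Bigl(\sum_{k\ge1}w(\zeta_i)W^k_{x_iy_{\sigma(i)}}(d\zeta_i)\Bigr)\PP(d\cC).
\]
Its mass is the $r$-particle density matrix $\gamma_r(x,y)$, and $\rho_r(x)=\gamma_r(x,x)$ is the $r$-point correlation function of $X$. We omit the index when $r=1$.

We use three consequences of these formulas. The first is the insertion identity
\begin{equation}\label{mecke}
 \EE\sum_{\ell\in\cC}F(\ell,\cC\setminus\ell)=\int w(\ell)\,\EE\bigl[e^{-V(\ell|\cC)}F(\ell,\cC)\bigr]\,\nu(d\ell).
\end{equation}
It also holds for the loops conditioned on given open paths, which are then included in $\cC$. By iteration, the factorial moment measures of the loops are bounded by the powers of $w\nu$.

Second, deleting a piece of a path and dropping its interactions gives an upper bound. Call runs $\zeta_1,\dots,\zeta_r$ of consecutive legs \emph{separated} if they are disjoint and each is followed by a leg that belongs to none of them. Deleting them leaves $r$ open paths. Hence, for prescribed lengths $k_i$ and $F\ge0$,
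\begin{equation}\label{delete}
 \EE\sum_{\text{separated}}F(\zeta_1,\dots,\zeta_r)\le
 \int F\,\gamma_r(y,x)\prod_iw(\zeta_i)W^{k_i}_{x_iy_i}(d\zeta_i)\,dx\,dy .
\end{equation}
In particular, the intensity measure of the legs is at most
\begin{equation}\label{intensity}
 w\,dx\,\bigl(W^1_{xx}+\gamma(y,x)\,dy\,W^1_{xy}\bigr).
\end{equation}
We compare it with the translation invariant measure $\Lambda=dx\,(W^1_{xx}+P_x)$ on legs.

Third, cut all legs in $\QQ_{x,y}$ at time $1/2$. Let $\mathbf v$ be the set of midpoints and $x\cup\mathbf u$ the set of initial points. The first halves join $x\cup\mathbf u$ to $\mathbf v$, the reversed second halves join $y\cup\mathbf u$ to $\mathbf v$, and the weight factorizes. If $\Psi_x(\mathbf u,\mathbf v)\ge0$ is $Z^{-1/2}$ times the total weight of the first halves, then
\begin{equation}\label{gram}
 \gamma_r(x,y)=\langle\Psi_x,\Psi_y\rangle,\qquad
 \QQ_{x,y}(\mathcal A)=\langle\Psi_x,\Psi_y^{\mathcal A}\rangle,\qquad 0\le\Psi^{\mathcal A}_y\le\Psi_y,
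\end{equation}
for every event $\mathcal A$ that depends only on second halves. Thus $\gamma_r(x,y)^2\le\rho_r(x)\rho_r(y)$.

\subsection{Collision estimates}

Divide $[0,1]$ into $\lceil\eps^{-2}\rceil$ equal \emph{steps}. Two legs \emph{touch} in a step if at some time in it their distance is at most the range of $U$. Let $\tch(\omega,\omega')$ count these steps, so that $1-e^{-V}\le\tch$. A path is \emph{regular} if
\[
 |\zeta_t-\zeta_{t'}|\le\eps^{-0.01}(|t-t'|+\eps^2)^{1/2}\qquad\text{for all }t,t'.
\]
A Brownian path of length $k\le\eps^{-2}$, or a bridge of that length with displacement $O(\sqrt k)$, is regular except with probability $O(\eps^\infty)$. If two regular legs touch in a step, their relative position at its start lies in a ball of volume $C\eps^{2.97}$ around the origin.

\begin{lemma}[Rough bounds]\label{lem-rough}
Bridges below are normalized and have length $k$ and displacement at most $k$.
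\begin{enumerate}
\item[(a)] Legs $j$ apart in a Brownian path satisfy $E\tch\le C\eps j^{-3/2}$. The sum of $E\tch$ over all pairs of legs of a bridge is at most $C\eps k$.
\item[(b)] For two independent bridges, the sum of $E\tch$ over pairs with one leg from each is at most $C\eps k$, if the pair of first legs and the pair of last legs are omitted. One bridge may be replaced by a Brownian leg with given initial (final) point. Then only the pair of first (last) legs is omitted.
\item[(c)] If $\omega$ is a leg of a Brownian path or bridge, then $E\int\tch(\omega,\omega')\Lambda(d\omega')\le C\eps$, each step contributing at most $C\eps^3$. The part where $\omega$ or $\omega'$ has diameter larger than $R$ is at most $C\eps e^{-R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=\omega-\omega'$, and let $I$ be a step starting at $t$. Touching in $I$ forces $|Y_t|\le C\eps+\osc_IY$. Condition on the increments of both legs on $I$. If $Y_t$ then has density at most $p$, the probability of touching is at most $Cp\,E(\eps+\osc_IY)^3\le Cp\eps^3$.

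The conditional law of $Y_t$ is Gaussian. For legs $j$ apart, its variance is at least $cj$ in a Brownian path and at least $c\min\{j,k-j\}$ in a bridge. For independent paths it is at least $c(d+d')$, where $d,d'$ are the time distances from the step to the nearest pinned end of each path. The pairs retained in (b) have $d+d'\ge1/2$. Summation gives (a) and (b). Part (c) follows from
\[
 \int\tch(\omega,\omega'+x)\,dx\le C\sum_I(\eps+\osc_I\omega+\osc_I\omega')^3
\]
and the Cauchy--Schwarz inequality.
\end{proof}

The scattering length enters through one known fact~\cite[Section~V]{SU}, \cite[Lemma~2.4]{NNSS}. For the unscaled potential, the kernel $K_t$ of $e^{2t\Delta}-e^{t(2\Delta-U)}$ satisfies $(8\pi t)^{-1}\iint K_t\to a$ as $t\to\infty$. In our units,
\begin{equation}\label{scatter}
 \iint K_\tau(y,y')\,dy\,dy'=g\tau(1+o(1))\qquad\text{if }\tau/\eps^2\to\infty .
\end{equation}
A \emph{slice} is an interval in $[0,1]$ of length between $\eps^{1/4}/2$ and $\eps^{1/4}$. A \emph{test path} is a Brownian path or a normalized Brownian loop whose length $J$ does not depend on $\eps$.

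\begin{lemma}[One slice]\label{lem-slice}
Let $\omega,\omega'$ be distinct legs of a test path, and let $p$ be the density of $\omega_t-\omega'_t$ at the origin. Uniformly over slices $I$,
\[
 E\bigl[1-e^{-V_I(\omega,\omega')}\bigr]=g|I|\,(p+o(1)).
\]
The same holds with $p=1$ for legs of two independent test paths, if $E$ includes integration over the translations of $\omega'$. In both cases $E[1-e^{-V}]\le g(p+o(1))$.
\end{lemma}

\begin{proof}
Let $I=[t,t+\tau]$. Given its values at the ends of $I$, the path $Y=\omega-\omega'$ is a bridge with generator $2\Delta$. The expectation therefore equals $\iint K_\tau(y,y')f(y,y')\,dy\,dy'$, where $f$ is the density of $(Y_t,Y_{t+\tau})$ divided by $G_{2\tau}(y-y')$.

The region $\max\{|y|,|y'|\}>\tau^{1/3}$ contributes $O(\eps^\infty)$, here and in~\eqref{scatter}, because $Y$ must travel a distance $\tau^{1/3}/2$ in time $\tau$. Each coordinate of $Y_{t+\tau}-Y_t$ is a centered Gaussian with variance $4\tau+O(\tau^2)$, and its covariance with $Y_t$ is $O(\tau)$. So $f=p+o(1)$ on the remaining region, and~\eqref{scatter} applies. The last claim follows from $1-e^{-V}\le\sum_I(1-e^{-V_I})$.
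\end{proof}

The sum of $p$ over all pairs of legs of a test path is
\begin{equation}\label{self}
 \mathfrak s=\sum_{j=1}^{J-1}(J-j)q_j\ \text{ for a Brownian path},\qquad
 \mathfrak s=\frac J{2q_J}\sum_{j=1}^{J-1}q_jq_{J-j}\ \text{ for a loop}.
\end{equation}

\begin{lemma}[Killing rate]\label{lem-rate}
Fix $J'\ge1$ and $\alpha\ge0$, and let $\eps\to0$ along a sequence. Let $\cC$ satisfy~\eqref{mecke}, and let $\zeta$ be an independent test path of length $J$. Center the coordinates at the initial point of $\zeta$. Suppose that on loops $\ell$ of length $j\le J'$ we have $w\le C$ and, locally in $\nu$-measure,
\[
 w(\ell)\to e^{-\alpha j},\qquad \EE e^{-V(\ell,\cC)}\to1 .
\]
Then
\[
 \liminf g^{-1}E\,\EE\bigl[1-e^{-V(\zeta|\cC)}\bigr]\ge\mathfrak s+J\sum_{j\le J'}e^{-\alpha j}q_j .
\]
\end{lemma}

\begin{proof}
Choose slices of total length $1-o(1)$, separated from each other and from $\{0,1\}$ by $2\sqrt\eps$. Let $\iota$ run over the choices of a slice $I$ and a pair of legs, where one leg belongs to $\zeta$ and the other to $\zeta$ or to a loop of length at most $J'$. With $\phi_\iota=1-e^{-V_I}$,
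\[
 1-e^{-V(\zeta|\cC)}\ge\sum_\iota\phi_\iota-\sum_{\iota<\iota'}\phi_\iota\phi_{\iota'} .
\]
In the double sum we replace the loops by independent loops with measure $C\nu$, and discard irregular paths. There are $O(\eps^{-4})$ choices of two steps and two pairs of legs. Closeness of the first pair at the start of its step has measure at most $C\eps^{2.97}$. If the second pair involves a new loop, its translation gives another factor $C\eps^{2.97}$. Otherwise the slices or the pairs differ. One leg of the second pair can then be resampled during a time $\sqrt\eps$ on either side of its step without affecting the first event, which gives a factor $C\eps^{2.97-3/4}$. The double sum therefore has expectation $O(\eps^{1.19})$.

By Lemma~\ref{lem-slice}, pairs within $\zeta$ contribute $g(\mathfrak s+o(1))$ to the single sum. By~\eqref{mecke}, the loops contribute
\[
 g\int\phi(\ell)\,w(\ell)\,\EE e^{-V(\ell|\cC)}\,\nu(d\ell),
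\]
where $g\phi(\ell)$ is the expectation over $\zeta$ of the terms involving $\ell$. The integral of $\phi$ over loops of length $j$ tends to $Jq_j$, again by Lemma~\ref{lem-slice}. The remaining factor is bounded and tends to $e^{-\alpha j}$ locally in measure, by the hypotheses and Lemma~\ref{lem-rough}(a).

It remains to see that $\phi$ is tight and uniformly integrable. As in Lemma~\ref{lem-rough}(c), times within $\theta$ of $\{0,1\}$ and paths of diameter larger than $1/\theta$ contribute $O(\theta)+o(1)$ to $\int\phi\,d\nu$. At the other times $\zeta$ has a bounded density. So the rest of $\phi$ is supported on loops in a fixed ball and is at most $C_\theta\eps^{-1}\sum_I(\eps+\osc_I\ell)^3$, summed over the steps of all legs of $\ell$. This is bounded in $L^2(\nu)$ on that set.
\end{proof}

\section{The normal phase}\label{sec-normal}

\begin{theorem}[Exponential decay]\label{theo-normal}
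Fix $0<\delta<\rho_c$. If $\mu_0\le g(2\rho_c-\delta)$, then
\[
 \gamma(x,y)\le C\eps^{-1}e^{-c\sqrt\eps\,|x-y|}.
\]
\end{theorem}

\begin{proof}
Choose $J\ge2$ and $\alpha_0>0$ such that
\begin{equation}\label{choiceJ}
 \sum_{j<J}(1-j/J)q_j+\sum_{j\le J}e^{-\alpha_0j}q_j>2\rho_c-\delta/4 .
\end{equation}
For $\kappa\in\RR^3$ with $|\kappa|^2=g\delta/4$, and a path $\zeta$ of length $k$, put
\[
 \chi_k=E_x\EE\bigl[w(\zeta)\,e^{\kappa\cdot(\zeta_k-x)}e^{-V(\zeta|\cC)}\bigr].
\]
Deleting the last leg gives $e^{\kappa\cdot(y-x)}\gamma(x,y)\le C\sum_{k\ge0}\chi_k$. Since $\chi_k\le C$ for $k<J$, it suffices to prove $\chi_{k+J}\le(1-c\eps)\chi_k$.

Condition on the first $k$ legs, include them in $\cC$, and call their final point $y$. Writing $\EE$ for the conditional expectation, we must show
\begin{equation}\label{one-step}
 E_y\EE\bigl[w(\zeta)\,e^{\kappa\cdot(\zeta_J-y)}e^{-V(\zeta|\cC)}\bigr]\le1-c\eps ,
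\end{equation}
where $\zeta$ now has length $J$. If $\mu(y)<-\alpha_0$, the left side is at most $e^{-\alpha_0J/2}+o(1)$ by~\eqref{mu-bound}. If $\mu(y)\ge-\alpha_0$, we claim that
\begin{equation}\label{kill}
 E_y\EE\bigl[1-e^{-V(\zeta|\cC)}\bigr]\ge gJ(2\rho_c-\delta/2).
\end{equation}
Suppose this fails along a sequence with $\eps\to0$ and $\mu(y)\to-\alpha\in[-\alpha_0,0]$. Then the left side tends to zero, so the interaction of the second leg of $\zeta$ with $\cC$ tends to zero in probability. In coordinates centered at $y$, the distribution under $\nu$ of either half of any leg is absolutely continuous with respect to the law of the same half of this second leg. Neither measure depends on $\eps$. Hence $\EE e^{-V(\ell,\cC)}\to1$ locally in $\nu$-measure. Lemma~\ref{lem-rate} and~\eqref{choiceJ} now give a contradiction, which proves~\eqref{kill}.

Except with probability $O(\eps^\infty)$, we have $e^{\kappa\cdot(\zeta_J-y)}\ge1-o(1)$. The left side of~\eqref{one-step} is therefore at most
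\[
 e^{gJ(2\rho_c-\delta)}\bigl(e^{gJ\delta/4}-gJ(2\rho_c-\delta/2)+o(\eps)\bigr)\le1-gJ\delta/8 .\qedhere
\]
\end{proof}

\section{Bounds on density}\label{sec-density}

\subsection{A cutoff and a class of external fields}

We modify the weight of a leg to
\begin{equation}\label{modified}
 w(\omega)=e^{\int_0^1\mu(\omega_t)dt+\frac12h(\omega_0)+\frac12h(\omega_1)}\,
 \one\bigl(\text{both halves of $\omega$ have diameter}\le\sqrt L\bigr),
\end{equation}
where $h$ is measurable and $|h|\le\eps$. The field multiplies the weight of a loop configuration by $e^{X(h)}$. Formulas \eqref{mecke}--\eqref{gram} remain valid.

The cutoff is harmless. In this paragraph only, constants may depend on $\eps$ and $\bar\mu$. By~\eqref{core}, the potential energy is at least $c\sum_Qn_Q(n_Q-1)$, where the $n_Q$ count particles in small cubes. Hence
\[
 \sum_i(\mu(x_i)+3)-\sum_{i<j}U(x_i-x_j)\le CL^3-\frac12\sum_i|v(x_i)|^2 .
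\]
Comparison with an ideal gas, and $Z\ge1$, give $\EE e^{|X|}\le e^{CL^3}$. Thus $\EE|X|^2\le CL^6$ and $\|\gamma\|\le CL^3$. Deleting the first and last leg of the open path yields the pointwise bound
\begin{equation}\label{crude}
 \gamma(x,y)\le CL^3 .
\end{equation}
This holds with or without the cutoff. By~\eqref{intensity} and~\eqref{mu-bound}, the cutoff condition fails in the original model with probability at most $CL^6e^{-cL}$. So for $h=0$ the cutoff changes $\EE|X|$ by a quantity tending to zero with $L$, and the original $\gamma$ is pointwise at least half the modified one. \emph{We use~\eqref{modified} in Sections~\ref{sec-density}--\ref{sec-order}.}

For fixed $M$ let $\cO_M=\{x:\mu(x)\le gM\}$. A path of nonzero weight and length at most $\eps^{-2}$ that meets $\cO_M$ stays in $\cO_{M+1}$. Its legs have weight at most $z=e^{C\eps}$. Since $M$ is arbitrary, we do not record such enlargements.

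Put $K=\lceil1/\eps\rceil$ and $\varphi_x(y)=\int w\,dW^K_{xy}$. For $x\in\cO_M$ we have $\varphi_x(y)\le CG_K(x-y)$. Deleting $K$ legs at each end of the open path, and using~\eqref{gram}, gives
\begin{equation}\label{smooth}
 \gamma(x,y)\le\sum_{j\le2K}z^jG_j(x-y)+\sqrt{u(x)u(y)},\qquad u(x)=\langle\varphi_x,\gamma\varphi_x\rangle ,
\end{equation}
for $x,y\in\cO_M$.

\subsection{A uniform upper bound}

\begin{lemma}\label{lem-crowd}
Fix $J$. For a finite family $\cC$ of legs, let $A_t$ be the $J\eps$-neighborhood of their positions at time $t$. Uniformly in $\cC$ and $x$, with $I=[1/2,7/8]$,
\[
 E_x\Bigl[e^{-V_I(\omega,\cC)}\int_I\one_{A_t}(\omega_t)\,dt\Bigr]=o(1).
\]
\end{lemma}

\begin{proof}
Let $b_t(y)=\min\{1,\eps^2\sum_{\omega'\in\cC}U(y-\omega'_t)\}$. For every $\theta>0$,
\[
 G_{\eps^2}*\one_{A_t}\le\theta+C_{\theta,J}\,G_{\eps^2}*b_t .
\]
Indeed, where the left side exceeds $\theta$, some leg is within distance $C_{\theta,J}\eps$, and~\eqref{core} applies. For any measurable $0\le\phi_t\le1$, the variables $\phi_t(\omega_t)-G_{\eps^2}*\phi_t(\omega_{t-\eps^2})$ are orthogonal at times more than $\eps^2$ apart. Their integral over $I$ has $L^2$ norm $O(\eps)$. Apply this to $\one_{A_t}$ and to $b_t$. Since $e^{-V_I}\int_Ib_t(\omega_t)\,dt\le\eps^2V_Ie^{-V_I}\le\eps^2$, the expectation is at most $\theta+C_{\theta,J}\eps$.
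\end{proof}

\begin{proposition}[Density bound]\label{prop-bound}
Uniformly in $|h|\le\eps$, we have $\gamma(x,y)\le C$ for $x,y\in\cO_M$.
\end{proposition}

\begin{proof}
By~\eqref{gram} it suffices to bound $\rho$, and we may assume $\sup_{\cO_M}\rho>2$. Choose $x_0$ at which
\[
 \rho(x)\bigl(1+L^{-2/3}\dist(x,\cO_M)\bigr)^{-100}
\]
is at least half its supremum. Then $\sup_{\cO_M}\rho\le2\rho(x_0)$, and $\dist(x_0,\cO_M)\le L^{0.7}$ by~\eqref{crude}. The ball of radius $L^{0.6}$ around $x_0$ lies in $\cO_{M+1}$, and $\gamma\le3\rho(x_0)$ there. Points outside this ball enter below with weights $O(e^{-\sqrt L})$. By~\eqref{crude} their contribution vanishes as $L\to\infty$, and we omit it.

Let $f(x)=c\eps^{3/2}\exp(-\sqrt{1+\eps|x-x_0|^2})$ with $\int f=1$, and put $n=\langle f,\gamma f\rangle$. We have $G_1*f\le e^{C\eps}f$ and $\varphi_{x_0}\le Cf$. So $\rho(x_0)\le C(1+n)$ by~\eqref{smooth}, and we must bound $n$.

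We shall choose $R$ large and then $J$ large. A leg is \emph{isolated} at time $t$ if no other leg is within distance $J\eps$. It is \emph{proper} if, on $[1/2,1]$, it stays within distance $R$ of its final point and is isolated for a total time at least $1/4$. A cube $Q$ of the unit grid is \emph{full} if at least $J$ proper legs end in it. This event depends only on second halves.

\smallskip\noindent\emph{Step 1: a full cube kills.} If $y$ lies in a full cube, we claim
\begin{equation}\label{full}
 E_y\bigl[f(\omega_1)(1-e^{-V(\omega,\cC)})\bigr]\ge c_RJ\eps f(y).
\end{equation}
Select $J$ proper legs ending in the cube. For $t\in[1/2,1]$, let $b_t$ be the sum of the right sides of~\eqref{core}, centered at those selected legs that are isolated at time $t$. Put $S_t=\int_{1/2}^tb_{t'}(\omega_{t'})\,dt'$. Then $S_1\le V(\omega,\cC)$ and $E_yS_1\ge c_RJ\eps$. By isolation, $G_\tau*b_t\le C\min\{\eps^{-2},\eps\tau^{-3/2}\}$ for $\tau\le J^2\eps^2$. For larger $\tau$ it is at most $CJ\eps\tau^{-3/2}$. The integral of these bounds over $\tau$ is bounded independently of $J$, so $E_yS_1^2\le CE_yS_1$. Hence
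\[
 E_y\bigl[1-e^{-S_1}\bigr]\ge E_y\frac{S_1}{1+S_1}\ge\frac{(E_yS_1)^2}{E_y(S_1+S_1^2)}\ge c_RJ\eps .
\]
To insert $f(\omega_1)$, write $1-e^{-S_1}=\int b_t(\omega_t)e^{-S_t}dt$ and use the Markov property. On the support of $b_t$ we have $G_{1-t}*f\ge f(y)/2$. This proves~\eqref{full}.

Write $n=n'+n''$, where $n'=\iint f(x)f(y)\,\QQ_{x,y}(\text{the cube of $y$ is full})\,dx\,dy$. Splitting off the last leg of the open path gives
\[
 n\le z\langle f,G_1*f\rangle+z\bigl(e^{C\eps}n-c_RJ\eps n'\bigr).
\]
Since $\langle f,G_1*f\rangle\le C\eps^{3/2}$, it follows that
\begin{equation}\label{nprime}
 c_RJn'\le C(1+n).
\end{equation}

\smallskip\noindent\emph{Step 2: the other cubes.} By~\eqref{gram} and the Cauchy--Schwarz inequality,
\[
 (n'')^2\le n\int f(y)\,\QQ_{y,y}(\text{the cube of $y$ is not full})\,dy
 \le Cn\sup_Q\EE\bigl[|X\cap Q|\,;\,Q\text{ is not full}\bigr].
\]
The last expectation is at most $J$ plus the mean number of improper legs ending in $Q$. Loops of length one contribute at most $C$. Other legs of diameter larger than $R$ contribute at most $Ce^{-R}\rho(x_0)$, by~\eqref{intensity}.

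Every remaining improper leg fails to be isolated for a time at least $1/8$ within $[1/2,7/8]$. Delete it, but keep its interaction with the other legs on this interval. On $[0,7/8]$ we have $W^1_{xy}\le CP_x$, so these legs contribute $o(1)R^3\rho(x_0)$ by Lemma~\ref{lem-crowd}. Altogether,
\[
 (n'')^2\le Cn\bigl[J+(e^{-R}+o(1))(1+n)\bigr].
\]
Fix $R$ so that $n''\le n/4+\sqrt{CJn}$. Then fix $J$ so that $n'\le(1+n)/4$ in~\eqref{nprime}. Adding the two bounds gives $n\le C$.
\end{proof}

In particular, the legs that meet $\cO_M$ have intensity at most $C\Lambda$.

\begin{proposition}[Correlation bounds]\label{prop-ruelle}
Let $-\eps\le h\le0$, and divide $\RR^3$ into cubic cells of side $s\ge\eps^{-1/3}$. For $x_1,\dots,x_r\in\cO_M$, let $m_i$ be the number of these points in the cell of $x_i$. Then
\begin{equation}\label{ruelle}
 \rho_r(x_1,\dots,x_r)\le\prod_{i=1}^rCm_i^2 .
\end{equation}
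Let $B_1,\dots,B_r\subset\cO_M$ be distinct cells, and let $F_i\ge0$ be a function of a path of length $k_i\le K$ that vanishes unless the path meets $B_i$. Then
\begin{equation}\label{runs}
 \EE\sum_{\rm separated}\prod_iF_i(\zeta_i)\le\prod_iC\int E_x\bigl[F_i(\zeta)(1+\diam\zeta/s)^8\bigr]\,dx .
\end{equation}
The constant $C$ is independent of $r$ and $s$.
\end{proposition}

\begin{proof}
For every $y$, the sum over cells satisfies $\sum_B\sup_{x\in B}G_j(x-y)\le C(s^{-3}+j^{-3/2})$. Hence $h'=c\sum_i\varphi_{x_i}/m_i$ obeys $0\le h'\le\eps$ and $\int h'\le Cr$. Proposition~\ref{prop-bound}, applied to the fields $h+th'$, gives
\[
 \log\EE e^{X(h')}=\int_0^1\!\!\int h'\rho_{h+th'}\,dx\,dt\le Cr .
\]
Since $X(\varphi_{x_i})\le c^{-1}m_i\exp(cX(\varphi_{x_i})/m_i)$, every index set $I$ satisfies
\begin{equation}\label{smooth-moment}
 \EE\prod_{i\in I}X(\varphi_{x_i})\le C^r\prod_{i=1}^rm_i .
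\end{equation}

In $\QQ_{x,x}$, let $I$ and $I'$ index the initial and final points of the open paths longer than $2K$. There are at most $4^r$ choices. Delete the shorter paths. With $\Gamma=\sum_{j\le2K}z^jG_j$, we have $\sum_l\Gamma(x_i-x_l)/m_l\le C$ for every $i$. So their total weight, summed over all pairings, is at most $C^r\prod_im_i$.

Delete $K$ legs at each end of the longer paths. What remains is at most $\langle\otimes_I\varphi_{x_i},\gamma_{|I|}\otimes_{I'}\varphi_{x_i}\rangle$. By~\eqref{gram}, this is bounded by the geometric mean of the two diagonal terms, and
\[
 \langle\otimes_I\varphi_{x_i},\gamma_{|I|}\otimes_I\varphi_{x_i}\rangle
 \le C^r\int\rho_{|I|}\,\otimes_I\varphi_{x_i}\le C^r\,\EE\prod_{i\in I}X(\varphi_{x_i}).
\]
With~\eqref{smooth-moment}, this proves~\eqref{ruelle}.

For arbitrary points $x_i$ put $d_i=1+\dist(x_i,B_i)/s$. The $B_i$ are distinct, so the sum of $d_i^{-4}$ over the points in any one cell is bounded. Thus $\sum_im_id_i^{-4}\le Cr$, and $\prod_im_i\le\prod_iCd_i^4$ by the arithmetic--geometric mean inequality. Use this for the initial and for the final points in~\eqref{delete}, together with $\gamma_r(y,x)^2\le\rho_r(x)\rho_r(y)$. This gives~\eqref{runs}.
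\end{proof}

\subsection{The particle number}

\begin{proposition}\label{prop-number}
Let $h=0$ and $\mu_0=gm$, with $m>0$ fixed. Then
\[
 L^{-3}\,\EE|X|=\zeta(3)+g\bigl[m\zeta(2)-2(4\pi)^{-3/2}\Sigma\bigr]+o(\eps).
\]
\end{proposition}

\begin{proof}
Here $\cO_m=\RR^3$, so $\gamma\le C$ everywhere. We use $v=v(x)$ as coordinate, with $dx=8L^3dv$. By~\eqref{mecke},
\[
 \rho(x)=\sum_j\int w(\ell)\,\EE e^{-V(\ell|\cC)}\,W^j_{xx}(d\ell).
\]
By~\eqref{delete}, the terms with $j>J$ sum to at most $CE_xw(\zeta|_{[0,J]})$, which tends to $Ce^{J(gm-|v|^2)}$ as $L\to\infty$. Also $\rho(x)\le Ce^{-|v|^2/2}$, by~\eqref{intensity} and~\eqref{mu-bound}. The region $|v|^2\le2gm$ has volume $O(\eps^{3/2})$. Hence
\begin{equation}\label{number}
 L^{-3}\,\EE|X|=8\sum_jq_j\int_{|v|^2>2gm}e^{j(gm-|v|^2)}(1-p_j(v))\,dv+o(\eps),
\end{equation}
where $p_j(v)$ is the mean of $1-e^{-V(\ell|\cC)}$ for a normalized loop of length $j$ at $x$. Lemma~\ref{lem-rough} gives $p_j\le C\eps j$. For fixed $j$ and $v\ne0$ we have
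\begin{equation}\label{pj}
 g^{-1}p_j(v)\to\frac j{2q_j}\sum_{i<j}q_iq_{j-i}+j\sum_{i\ge1}e^{-i|v|^2}q_i .
\end{equation}
The lower bound is Lemma~\ref{lem-rate}, whose hypothesis follows from Lemma~\ref{lem-rough}(c). For the upper bound, sum $1-e^{-V}$ over pairs of legs. Lemma~\ref{lem-slice} and~\eqref{mecke} handle the pairs within $\ell$ and the loops of length at most $J'$. By~\eqref{delete}, the legs of longer loops have intensity at most $C(e^{-(J'-1)|v|^2}+o(1))\Lambda$ at bounded distance from $x$. Their contribution vanishes as $J'\to\infty$, by Lemma~\ref{lem-rough}(c).

We have $8q_j\int e^{-j|v|^2}dv=j^{-3}$. The integrand in~\eqref{number} differs from $e^{-j|v|^2}$ by at most $C\eps je^{-j|v|^2/2}$, so dominated convergence applies to the first-order term. After symmetrizing the first sum in~\eqref{pj}, its coefficient is
\[
 m\zeta(2)-16\sum_{i,j}jq_iq_j\int e^{-(i+j)|v|^2}dv=m\zeta(2)-2(4\pi)^{-3/2}\Sigma .\qedhere
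\]
\end{proof}

\section{Excess density above the threshold}\label{sec-excess}

Fix $0<\delta<1/(8\pi)$. In this section and the next, assume $\mu_0\ge g(2\rho_c+6\delta)$. We work in the shell
\[
 \cD=\{x:\ g(2\rho_c+5\delta)\le\mu(x)\le g(2\rho_c+6\delta)\}.
\]
The bounds of Section~\ref{sec-density} apply there, however dense the center of the trap may be.

\begin{theorem}[Density lower bound]\label{theo-excess}
There is $b>0$, independent of $\eps$, such that $\rho(x_0)\ge\rho_c+3b$ for all $x_0\in\cD$ and all fields with $-g\delta\le h\le0$.
\end{theorem}

We center the coordinates at $x_0$. Regular legs within distance $1/\eps$ of the origin satisfy
\begin{equation}\label{w-lower}
 w\ge e^{g(2\rho_c+3\delta)}.
\end{equation}

\begin{lemma}[Instability]\label{lem-unstable}
There is $c>0$ such that the function $u$ in~\eqref{smooth} satisfies $u(x)\ge c$ for some $|x|\le c^{-1}\eps^{-1/2}$.
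\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\eps\to0$, and $L$ as large as we please, along which $u\to0$ uniformly on $\{|x|\le R\eps^{-1/2}\}$ for every $R$.

Let $e_0=g\delta/100$, and let $f\propto e^{-e_0|x|^2/6}$ be the $L^2$-normalized ground state of $-\Delta+e_0^2|x|^2/9$. Its energy is $e_0$. On a time interval $[0,j]$, the associated stationary Ornstein--Uhlenbeck process $\zeta$ has a law bounded by
\begin{equation}\label{OU}
 e^{e_0j}f(\zeta_0)f(\zeta_j)\,dx\,P_x\le\tfrac12e^{e_0j}\bigl(f(\zeta_0)^2+f(\zeta_j)^2\bigr)\,dx\,P_x .
\end{equation}
So a nonnegative translation invariant function of $j$ consecutive legs has mean at most $e^{e_0j}$ times its Brownian mean.

Put $k=\lceil\eps^{-1/10}\rceil$. Run $\zeta$, independently of $\cC$, for a time $J=2(g\delta)^{-1}\log(1/\eps)+O(k)$ that is a multiple of $k$. Then $e^{e_0J}\le C\eps^{-1/50}$. Cut $\zeta$ into blocks $\zeta^i$ of length $k$. A block is \emph{good} if it is regular and stays within distance $1/\eps$ of the origin. This fails with probability $O(\eps^\infty)$. By~\eqref{OU}, \eqref{w-lower} and Proposition~\ref{prop-bound},
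\begin{equation}\label{contradiction}
 e^{-e_0J}e^{gJ(2\rho_c+3\delta)}\,E\bigl[e^{-V(\zeta|\cC)};\text{ all blocks good}\bigr]
 \le C\|f\|_1^2\le C\eps^{-3/2}.
\end{equation}
We bound this expectation from below. Let $\cF$ be generated by $\cC$ and the endpoints of the blocks. The blocks are independent given $\cF$. Put
\[
 p_i=1-E\bigl[e^{-V(\zeta^i|\cC)}\one(\zeta^i\text{ good})\,\big|\,\cF\bigr].
\]

\smallskip\noindent\emph{The mean of $p_i$.} By~\eqref{OU} and Lemmas~\ref{lem-rough}(a) and~\ref{lem-slice}, pairs of legs within a block contribute at most $gk(\rho_c+o(1))$. For the legs of $\cC$, insert~\eqref{smooth} into~\eqref{intensity}. The measure $G_j(x-y)\,dx\,dy\,W^1_{xy}$ is $q_{j+1}$ times the law of a leg of a normalized loop of length $j+1$, integrated over translations. It is at most $q_j\Lambda$. So these terms and $dx\,W^1_{xx}$ contribute at most $gk(\rho_c+o(1))$, by Lemmas~\ref{lem-slice} and~\ref{lem-rough}(c).

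The remaining intensity is at most $C\sqrt{u(x)}\,dx\,P_x$. It contributes $o(\eps k)$ by Lemma~\ref{lem-rough}(c), because $u$ is bounded and tends to zero on the scale $\eps^{-1/2}$ of $f$. Thus $Ep_i\le gk(2\rho_c+o(1))$. By Markov's inequality,
\begin{equation}\label{markov}
 P\Bigl(\sum_ip_i\le gJ(2\rho_c+\delta)\Bigr)\ge c .
\end{equation}

\smallskip\noindent\emph{The maximum of $p_i$.} Touches involving the first or last leg of a block contribute at most $C\eps J/k=o(1)$ to $E\sum_ip_i$. Blocks that are not good contribute $O(\eps^\infty)$. With probability $1-o(1)$, all legs of $\cC$ that come within distance $2/\eps$ of the origin are regular, and at most $k^4$ of them start within distance $k$ of any given block endpoint. The second statement follows from~\eqref{ruelle} with a large fixed $r$.

On an inner leg of a block, the position of $\zeta$ has a bounded density given $\cF$ and given its position on any other leg at the same time. On the above event, the other touches therefore contribute at most $Ck\cdot k^4\eps^{-2}\eps^{2.97}=o(1)$ to each $p_i$. Hence $\max_ip_i\to0$ in probability.

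\smallskip\noindent\emph{Different blocks.} Let $S$ be the sum of $\tch$ over pairs of legs in different blocks. By~\eqref{OU} and Lemma~\ref{lem-rough}(a),
\[
 ES\le Ce^{e_0J}\,\eps\,\frac Jk\sum_{j\ge1}\min\{j,k\}j^{-3/2}\le C\eps^{1/20-1/50}\log(1/\eps)=o(1).
\]
If all $p_i\le1/2$, conditional independence gives
\[
 E\bigl[e^{-V(\zeta|\cC)};\text{ all blocks good}\,\big|\,\cF\bigr]\ge\bigl(1-4E[S|\cF]\bigr)\prod_i(1-p_i).
\]
By~\eqref{markov}, the expectation in~\eqref{contradiction} is thus at least $ce^{-gJ(2\rho_c+2\delta)}$. The left side of~\eqref{contradiction} is then at least $c\eps^{-2+1/50}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo-excess}]
By~\eqref{mecke} and Lemma~\ref{lem-rough}, loops of each fixed length $j$ contribute $q_j+o(1)$ to $\rho(x_0)$. It suffices to find a further contribution of order one from loops whose length diverges.

We have $\gamma\le C$ and $\varphi_x\le CG_K(x-\cdot)$. So Lemma~\ref{lem-unstable} provides a set $\mathcal A$ of pairs $(y,y')$, of measure at least $c\eps^{-3}$, on which $\gamma(y,y')\ge c$ and the mutual distances of $x_0,y,y'$ lie between $c\eps^{-1/2}$ and $C\eps^{-1/2}$.

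Let $k=\lceil\theta/\eps\rceil$ with $\theta$ small and fixed. Close the open path in $\QQ_{y,y'}$ by two normalized bridges of length $k$, from $y'$ to $x_0$ and from $x_0$ to $y$. Under $\QQ_{y,y'}$, the nearby legs other than the first and last leg of the open path have intensity at most $C\Lambda$. Indeed, deleting one leaves at most two open paths, and $\gamma,\gamma_2\le C$. Up to mass $O(\eps^\infty)$, the first and last legs are dominated by $C$ times a Brownian leg starting at $y$ and one ending at $y'$.

By Lemma~\ref{lem-rough}, the configurations in which a new leg touches any other leg have mass at most $C\eps k+o(1)$. The pairs omitted in part (b) of that lemma are pinned $c\eps^{-1/2}$ apart and cannot touch when they are regular. By~\eqref{w-lower}, loops longer than $2k$ therefore contribute at least
\[
 \iint_{\mathcal A}G_k(y'-x_0)\,G_k(x_0-y)\,\bigl(c-C\theta-o(1)\bigr)\,dy\,dy'
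\]
to $\rho(x_0)$. For small $\theta$, this is bounded below independently of $\eps$.
\end{proof}

\section{The condensed phase}\label{sec-order}

\begin{theorem}[Condensation]\label{theo-order}
If $h=0$ and $\mu_0\ge g(2\rho_c+6\delta)$, then $\|\gamma\|\ge c\,\eps^3\mu_0^{-3/2}L^3$.
\end{theorem}

A family of events $(\mathcal A_B)$, indexed by sites of $\ZZ^3$, is \emph{$\theta$-sparse} if $P(\bigcap_{B\in S}\mathcal A_B)\le\theta^{|S|}$ for every finite set $S$ of sites. A union of $j$ such families is $j\theta^{1/j}$-sparse. To show sparseness with an arbitrarily small parameter, it suffices to treat sets $S$ whose sites are at least $100$ apart. Lattice distances are taken in the maximum norm. A set is \emph{$j$-connected} if it is connected by jumps of length at most $j$.

\subsection{A lattice estimate}

Let $\LL=[-10r,10r]^3\cap\ZZ^3$ and $\LL^+=[-11r,11r]^3\cap\ZZ^3$, with $r$ large. Throughout this subsection, $A,A'\in[-r,r]^3$ are sites whose first coordinates satisfy $d:=A_1-A'_1\ge r$. The following construction is a variant of those in~\cite{BPP,HM}.

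\begin{lemma}[Random routes]\label{lem-routes}
There are an absolute constant $c_0>0$ and a random self-avoiding nearest-neighbor path $\Gamma$ from $A'$ to $A$ in $[-2r,2r]^3$ such that, for an independent copy $\Gamma'$,
\[
 E\exp\Bigl(c_0\sum_{B\in\Gamma}e^{-\dist(B,\Gamma')}\Bigr)\le2 .
\]
\end{lemma}

\begin{proof}
Let $\xi_{ji}$ be independent and uniform on $[-1,1]^2$, and put
\[
 Y(t)=\sum_{j\ge0}\sum_i2^{3j/4}\xi_{ji}\,(1-|2^{-j}t-i|)_+,
\]
keeping only the tent functions supported in $[0,d]$. Then $Y$ is uniformly Lipschitz and $|Y|\le Cr^{3/4}$. Let $\Gamma$ follow the curve $A'+t(A-A')/d+(0,Y(t))$ within bounded distance. The sum in the lemma is at most $C\sum_{t=0}^d\chi_t$, where $\chi_t=e^{-c|Y(t)-Y'(t)|}$.

Let $\cF_t$ be generated by $Y'$ and those $\xi_{ji}$ whose tents do not vanish on $[0,t]$. Suppose $l=\min\{t'-t,d-t'\}\ge4$. Some tent with $l/4<2^j\le l/2$ has height at least $1/2$ at $t'$ and is supported in $(t,d)$. So $Y(t')$ has conditional density at most $Cl^{-3/2}$ given $\cF_t$. Hence $\sum_{t'\ge t}E[\chi_{t'}|\cF_t]\le C$. It follows that $E(\sum_t\chi_t)^n\le n!\,C^n$, which proves the lemma.
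\end{proof}

A \emph{table} is an array $\bn=(n_{BB'})$ of nonnegative integers, indexed by ordered pairs of equal or nearest-neighbor sites of $\LL^+$. Its \emph{margins} are its row and column sums, and its weight is $W(\bn)=\prod 1/n_{BB'}!$. For given margins, let $\cN$ be the set of tables with these margins. Let $\cN_{A,A'}$ be the set of tables whose row sum at $A$ and column sum at $A'$ are instead smaller by one. Put
\[
 Q(A,A')=W(\cN_{A,A'})/W(\cN).
\]
Let $\cB_j(\bn)$ be the set of sites of $\LL$ whose row has an entry smaller than $j$.

\begin{proposition}\label{prop-table}
There are absolute constants $n_0$ and $\theta_0>0$ with the following property. Let $\bn$ be a random table whose law, given its margins, is proportional to $W$. If the events $\{B\in\cB_{n_0+2}(\bn)\}$ are $\theta_0$-sparse, then
\[
 E\bigl[Q(A,A')+Q(A',A)\bigr]\ge1/3 .
\]
\end{proposition}

\begin{proof}
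\emph{Typical tables.} For $S\subset\LL$, let $H(S)$ be the union of the $2$-connected components of $S$ that are within distance one of both $\Gamma$ and $\Gamma'$. The function
\[
 \Phi(S)=E_{\Gamma,\Gamma'}\exp\bigl(2|\Gamma\cap\Gamma'|/n_0+2|H(S)|\bigr)
\]
is increasing in $S$. There are at most $C^l$ sets of size $l$ that are $2$-connected and contain a given site. For fixed $\Gamma,\Gamma'$, sparseness therefore gives
\[
 Ee^{2|H(\cB_{n_0+2}(\bn))|}\le\exp\sum_P(e^2\theta_0)^{|P|}\le\exp\Bigl(\frac{c_0}2\sum_{B\in\Gamma}e^{-\dist(B,\Gamma')}\Bigr)
\]
if $\theta_0$ is small. Here $P$ runs over the $2$-connected sets within distance one of both routes. With $n_0\ge\max\{100,4/c_0\}$, Lemma~\ref{lem-routes} yields $E\Phi(\cB_{n_0+2}(\bn))\le2$.

Call $\bn$ \emph{typical} if $\Phi(\cB_{n_0+2}(\bn))\le8$, and no $1$-connected component of $\cB_{n_0+2}(\bn)$ has diameter at least $r$, contains $A$ or $A'$, or separates one of them from infinity. By Markov's inequality and the same counting, $\bn$ is typical with probability at least $1/2$ when $\theta_0$ is small. Fix the margins, and let $\cT\subset\cN$ be the set of typical tables. We shall prove
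\begin{equation}\label{table-CS}
 W(\cT)^2\le8\,W(\cN_{A,A'})\,W(\cN_{A',A}).
\end{equation}
Then $Q(A,A')+Q(A',A)\ge2^{-1/2}W(\cT)/W(\cN)$, and the proposition follows.

\smallskip\noindent\emph{Detours.} For $\bn\in\cT$, let $F$ be the union of the $1$-connected components of $\cB_{n_0}(\bn)$ that meet $\Gamma$. We use a lemma of Kesten; see~\cite{Tim}. For a finite $1$-connected subset of $\ZZ^3$, the sites at distance one from it that are joined to infinity by a nearest-neighbor path avoiding it form a nearest-neighbor connected set.

For one component after another, replace the part of $\Gamma$ between its first and last visit by a path in this boundary. Then erase loops. We obtain a self-avoiding path $\hat\Gamma=(B_0=A',\dots,B_l=A)$ in $\LL\setminus\cB_{n_0}(\bn)$, each site of which is on $\Gamma$ or at distance one from $F$. We choose it as a function of $(\Gamma,F)$. With $\mathbf e_{BB'}$ the unit tables, put
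\[
 \bd=\sum_{i<l}\mathbf e_{B_iB_{i+1}}-\sum_{i\le l}\mathbf e_{B_iB_i}.
\]
Then $\bn+\bd\in\cN_{A,A'}$.

\smallskip\noindent\emph{The second moment.} The measure $\sum_{\bn\in\cT}W(\bn)P_\Gamma(\bn+\bd=\cdot)$ on $\cN_{A,A'}$ has mass $W(\cT)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{second}
 W(\cT)^2\le W(\cN_{A,A'})\,E_{\Gamma,\Gamma'}\sum_{\substack{\bn,\bn'\in\cT\\ \bn+\bd=\bn'+\bd'}}\frac{W(\bn)W(\bn')}{W(\bn+\bd)},
\end{equation}
where primed objects are built from $(\Gamma',\bn')$. Put $\bk=\bn-\bd'=\bn'-\bd$. On an entry $e$ used by both $\bd$ and $\bd'$, they have the same sign and $n_e\ge n_0$. On every other entry, $\bk$ agrees with $\bn$ or $\bn'$. So $\bk$ is a table, and
\begin{equation}\label{ratio}
 \frac{W(\bn)W(\bn')}{W(\bn+\bd)}=W(\bk)\prod_{e\text{ used by both}}\frac{n_e+1}{n_e}
 \le W(\bk)\,e^{2|\hat\Gamma\cap\hat\Gamma'|/n_0}.
\end{equation}

Fix $\bk,\Gamma,\Gamma'$, and put $H=H(\cB_{n_0+1}(\bk))$. The set $\cB_{n_0+1}(\bk)$ contains $\cB_{n_0}(\bn)$ and $\cB_{n_0}(\bn')$. A common site of $\hat\Gamma$ and $\hat\Gamma'$ is therefore in $\Gamma\cap\Gamma'$ or within distance one of $H$. Thus $|\hat\Gamma\cap\hat\Gamma'|\le|\Gamma\cap\Gamma'|+27|H|$.

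Next we count the pairs $(\bn,\bn')$ that give this $\bk$. The tables $\bn$ and $\bk$ differ only in the rows of sites of $\hat\Gamma'$. A $2$-connected component of $\cB_{n_0+1}(\bk)$ that contains such a site must meet $\Gamma'$. Hence $\cB_{n_0}(\bn)$ and $\cB_{n_0}(\bk)$ agree on every component that meets $\Gamma$ and is not in $H$. So $F$, and with it $\bd$, is determined by $\cB_{n_0}(\bn)\cap H$. Likewise $\bd'$ is determined by $\cB_{n_0}(\bn')\cap H$. There are thus at most $4^{|H|}$ pairs.

Since $\log4+54/n_0<2$, the expectation in~\eqref{second} is at most $\sum_\bk W(\bk)\Phi(\cB_{n_0+1}(\bk))$, summed over the tables $\bk$ that occur. Each of them satisfies $\cB_{n_0+1}(\bk)\subset\cB_{n_0+2}(\bn)$ for some typical $\bn$, so $\Phi\le8$. Finally, $\bk\mapsto\bk-\mathbf e_{AA}-\mathbf e_{A'A'}$ is an injection into $\cN_{A',A}$ that does not decrease $W$. This proves~\eqref{table-CS}.
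\end{proof}

\subsection{From loops to tables}

Put $k=\lceil\eps^{-3/4}\rceil$ and $s=R\sqrt k$, so that $\eps k\to0$ and $\eps s^3\to\infty$. We shall choose $R$ large, then a number $D$ large, and then $\eps$ small. The shell $\cD$ contains a ball of radius $c\eps\mu_0^{-1/2}L$. Identify $\LL^+$ with a cube of cells of side $s$ in this ball, with
\begin{equation}\label{rs}
 rs\ge c\eps\mu_0^{-1/2}L .
\end{equation}

Mark each particle independently with probability $p=D/s^3$. If $x$ is marked and $\pi x,\dots,\pi^kx$ are not, the run of $k$ legs from $x$ to $\pi^kx$ is a \emph{strand}. The strands are separated.

A pair $(x,y)$ is \emph{admissible} if its points lie in equal or nearest-neighbor cells of $\LL^+$. A path of length $k$ is \emph{local} if it is regular, has diameter at most $10s$, and has admissible endpoints. Local paths have $1\le w\le2$. So there is $\kappa=\kappa(R)>0$ with
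\[
 \kappa k^{-3/2}\le M_{xy}:=\int_{\rm local}w\,dW^k_{xy}\le k^{-3/2}
\]
for all admissible pairs. Let $P_{xy}=M_{xy}^{-1}\one_{\rm local}\,w\,W^k_{xy}$. As in the splitting technique for Markov chains~\cite{Num}, declare a local strand from $x$ to $y$ \emph{free} with probability $\kappa k^{-3/2}/M_{xy}\ge\kappa$, independently of the others. Apart from interactions, a free strand then carries the weight $\kappa_0P_{xy}$, where
\[
 \kappa_0=p(1-p)^k\kappa k^{-3/2}
\]
does not depend on $(x,y)$.

Remove the free strands. The \emph{remainder} consists of marked loops and of marked paths that lead from the ends of the free strands to their starts. Each of these paths terminates at a marked point. So the remainder alone decides which of its own marked points begin strands. Any reconnection of the starts to the ends by local paths is therefore a configuration with exactly these paths as its free strands. Given the remainder, the law of the free strands is proportional to
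\begin{equation}\label{conditional}
 \sum_\sigma e^{-V(\text{free strands}\,|\,\text{remainder})}\prod_{(x,y)\in\sigma}P_{xy},
\end{equation}
where $\sigma$ runs over the perfect matchings of starts to ends by admissible pairs.

We now sample all possible strands in advance. For each admissible pair of a start $x$ and an end $y$, take an independent \emph{candidate} with law $P_{xy}$. For each pair of legs of which at least one lies in a candidate, take an independent exponential threshold of mean one. The two legs \emph{collide} if $V$ exceeds the threshold. The \emph{environment} $\cE$ consists of the remainder, the candidates and the thresholds.

A matching, not necessarily perfect, is \emph{valid} if its candidates do not collide with themselves, with each other, or with the remainder. Let $d\cE$ be the product of the weight of the remainder, the factor $1/Z$, a factor $\kappa_0$ for each start, and the laws of the candidates and thresholds. By~\eqref{conditional}, $d\cE$ times counting measure on valid perfect matchings $\sigma$ is a probability measure that extends $\PP$. Given the configuration and its free strands, the unused candidates are independent with laws $P_{xy}$.

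A cell is \emph{clean} if no candidate starting in it collides with itself, with the remainder, or with a candidate that has a different start and a different end. This depends only on $\cE$. Let $n_{BB'}$ be the number of pairs of $\sigma$ from $B$ to $B'$ if both cells are clean, and zero otherwise.

\begin{lemma}\label{lem-reduction}
The law of $\bn$ given its margins is proportional to $W$, and
\[
 \EE\,Q(A,A')\le\kappa_0\iint_{A\times A'}\gamma(x,y)\,dx\,dy .
\]
\end{lemma}

\begin{proof}
Condition on $\cE$ and on the pairs of $\sigma$ that have a point in a cell that is not clean. The remaining points lie in clean cells, so every admissible matching among them extends the conditioned pairs to a valid matching. Let $\Pi$ be the product of the factorials of the margins. A table $\bn\in\cN$ arises from exactly $\Pi\,W(\bn)$ such matchings, which proves the first claim. In the same way, $\Pi\,W(\cN_{A,A'})$ counts those that leave exactly one start in $A$ and one end in $A'$ unmatched.

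Summing over the conditioned pairs shows that $\EE Q(A,A')$ is at most the $d\cE$-integral of the number of valid matchings that miss exactly one start $x\in A$ and one end $y\in A'$. Integrate out the thresholds and the unused candidates. Each such matching gives a configuration with one open path from $y$ to $x$, with marks on the particles other than $x,y$, and with some strands declared free. We regard $x$ as marked and $y$ as unmarked. These data determine the remainder and the matching. Their weight is that of $\QQ_{y,x}$, times the probabilities of the marks and declarations, times the one unused factor $\kappa_0$. The probabilities sum to at most one.
\end{proof}

\subsection{Bad cells are sparse}

\begin{lemma}\label{lem-sparse}
One can choose $R$ and $D$, independently of $\eps$, such that the events $\{B\in\cB_{n_0+2}(\bn)\}$ are $\theta_0$-sparse.
\end{lemma}

\begin{proof}
A particle is \emph{long} if its loop is longer than $k$. We list nine families of events and show that each is sparse with an arbitrarily small parameter. Let $S\subset\LL^+$ consist of cells at least $100$ apart, and let $\bar S$ be their union.

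\smallskip\noindent(1) \emph{$B$ contains fewer than $bs^3$ long particles.} Apply Theorem~\ref{theo-excess} to the fields $-tg\delta\one_{\bar S}$ and integrate over $t\in[0,1]$. This gives
\[
 \log\EE e^{-g\delta|X\cap\bar S|}\le-g\delta(\rho_c+3b)s^3|S| .
\]
Let $N'$ count the particles in $\bar S$ that are not long. The bound on the factorial moments of the loops gives
\[
 \log\EE e^{\eps N'}\le\eps e^{\eps k}z^k\rho_cs^3|S|=\eps(\rho_c+o(1))s^3|S| .
\]
So the events that $B$ has at most $(\rho_c+2b)s^3$ particles are $e^{-c\eps s^3}$-sparse. So are the events that at least $(\rho_c+b)s^3$ of its particles are not long.

\smallskip\noindent(2) \emph{$B$ contains at least $bs^3$ long particles, but fewer than $bD/2$ of them are marked.} These events are $e^{-cD}$-sparse, by independence of the marks.

\smallskip\noindent(3) \emph{Some marked long particle $x\in B$ does not begin a strand.} Then the next marked particle $x'\ne x$ on its loop is at most $k$ legs ahead. The map $x\mapsto x'$ is injective. So for at least a third of the cells of $S$, the pairs $\{x,x'\}$ are disjoint. By~\eqref{ruelle}, the probability is at most $2^{|S|}(Cs^3kp^2)^{|S|/3}$, and $s^3kp^2\le D^2k^{-1/2}=o(1)$.

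\smallskip\noindent(4) \emph{More than $bD/4$ strands start in $B$ and are irregular or leave $B$.} Choose one such strand in each cell of $S$ and apply~\eqref{runs}, with a factor $p$ for each mark. Each factor is at most $Cps^2\sqrt k=CD/R$. By Markov's inequality, the events are $C/(bR)$-sparse. Here $C$ is independent of $R$ and $D$.

\smallskip\noindent(5) \emph{At least $bD/4$ local strands lie in $B$, but fewer than $\kappa bD/8$ of them are free.} These events are $e^{-c\kappa D}$-sparse.

\smallskip\noindent(6) Let $Y$ be the set of marked particles or its image under $\pi^k$. Given the loops, either set contains each particle independently with probability $p$. Put
\[
 I(x)=\sum_{x'\in X:\ 0<|x'-x|\le30s}|x'-x|^{-1}.
\]
The event is that \emph{$|Y\cap B|>D^{3/2}$, or $I(x)>\eps^{-0.01}s^2$ for some $x\in Y\cap B$.} By~\eqref{ruelle},
\[
 \EE\prod_{B\in S}|Y\cap B|\le(CD)^{|S|},\qquad
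 \EE\prod_{B\in S}\sum_{x\in Y\cap B}I(x)\le(CDs^2)^{|S|},
\]
and Markov's inequality applies.

\smallskip\noindent(7) \emph{An irregular leg of the configuration meets $B$.} Let $N(\omega)$ be the number of cells met by $\omega$. Up to a constant factor, it is bounded by one plus the number of successive exits from unit balls. That number has all exponential moments for a Brownian leg, and also for a loop of length one, by treating its two halves separately.

Choose a minimal family of irregular legs that meets every cell of $S$. Each of them meets a cell of $S$ that the others do not. Split the family into the loops of length one and three separated families. One of these four classes has $\sum N(\omega)\ge|S|/4$. By~\eqref{mecke} and~\eqref{runs}, for any fixed $t>0$ the probability is at most
\[
 2e^{-t|S|/4}\prod_{B\in S}\Bigl(1+C\int_{\omega\text{ irregular, meets }B}e^{tN(\omega)}(1+\diam\omega)^8\,\Lambda(d\omega)\Bigr).
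\]
The integral is $O(\eps^\infty)$, and $t$ can be taken large.

\smallskip\noindent(8) \emph{$B$ is not clean, although neither (6) nor (7) occurs within $50$ cells of $B$.} Condition on the configuration and its free strands. Since $\sigma$ is valid, the collision involves an unused candidate $\zeta$, say from $x$ to $y$, that starts within distance $21s$ of $B$. There are at most $CD^3$ of these. It must touch itself, another such candidate with different start and end, or a regular leg $\omega$ of the configuration with $\omega_0\ne x$ and $\omega_1\ne y$.

The law of $\zeta$ is at most twice that of a normalized bridge, and the law of its first half is at most $C_RP_x$. Let $\omega$ be a fixed regular leg and put $d=|\omega_0-x|$. In the step starting at time $t\le k/2$, the path $\zeta$ touches $\omega$ with probability at most $C_R\eps^{2.97}t^{-3/2}$. If $d\ge C\eps^{0.99}$, regularity excludes $t<c\eps^{0.02}d^2$. Summing over steps, the first half of $\zeta$ touches $\omega$ with probability at most $C_R\eps^{0.96}/d$. For smaller $d$ this bound is trivial. The second half is treated in the same way, with $|\omega_1-y|$ in place of $d$.

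The legs of the configuration thus contribute at most $C_R\eps^{0.96}(I(x)+I(y))\le C_R\eps^{1/5}$. The same bound covers the pair of first legs and the pair of last legs of two unused candidates. All remaining pairs of legs, within one unused candidate or between two, contribute $O(\eps k)$ by Lemma~\ref{lem-rough}. So some touch occurs with conditional probability $o(1)$. Different cells of $S$ involve disjoint sets of unused candidates, which are independent.

\smallskip\noindent(9) \emph{For a nearest neighbor $B'$ of $B$, we have $n_{BB},n_{B'B'}\ge\kappa bD/8$, $n_{B'B}\le D^{3/2}$ and $n_{BB'}<n_0+2$.} Fix the direction of $B'-B$. Adding $\mathbf e_{BB'}+\mathbf e_{B'B}-\mathbf e_{BB}-\mathbf e_{B'B'}$ preserves the margins and multiplies $W$ by
\[
 \frac{n_{BB}\,n_{B'B'}}{(n_{BB'}+1)(n_{B'B}+1)}\ge c\kappa^2\sqrt D .
\]
Doing this at all cells of $S$ is injective. By Lemma~\ref{lem-reduction}, the events are $C\kappa^{-2}D^{-1/2}$-sparse.

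\smallskip
We choose $R$ to control (4). We then choose $D$ to control (2), (5), (6) and (9), with $\kappa bD/8\ge n_0+2$. Finally we take $\eps$ small. Suppose none of the nine events occurs within $60$ cells of $B$. Then $B$ and its neighbors are clean, and each contains at least $\kappa bD/8$ free strands. Since (6) and (9) do not occur, $B\notin\cB_{n_0+2}(\bn)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo-order}]
Proposition~\ref{prop-table} and Lemmas~\ref{lem-reduction} and~\ref{lem-sparse} give
\[
 \iint_{A\times A'}\gamma(x,y)\,dx\,dy\ge\frac1{6\kappa_0}\ge\frac{s^6}{6R^3D}
\]
for at least $cr^6$ pairs of cells in $[-r,r]^3$. The kernel $\gamma$ is nonnegative. Testing it on the indicator function of the union of these cells gives $\|\gamma\|\ge c(rs)^3$. Now use~\eqref{rs}.
\end{proof}

\section{The critical-temperature shift}\label{sec-temperature}

\begin{proof}[Proof of Theorem~\ref{theo-main}]
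By the discussion following~\eqref{modified}, Proposition~\ref{prop-number} and Theorem~\ref{theo-order} hold without the cutoff. We may assume $\eta<1$. Put $t=T/T_0$. The thermodynamic limit is $L\to\infty$ at fixed $\eps$, with
\begin{equation}\label{dictionary}
 \eps=\sqrt{4\pi t}\,\xi,\qquad N/L^3=\zeta(3)\,t^{-3}.
\end{equation}
Since $\rho_c=(4\pi)^{-3/2}\zeta(3/2)$ and $2g(4\pi)^{-3/2}=4\xi\sqrt t$, Proposition~\ref{prop-number} at chemical potential $g(2\rho_c+d)$ reads
\begin{equation}\label{number-final}
 L^{-3}\,\EE|X|=\zeta(3)\bigl[1+3\bigl(\CG+c_1d+o(1)\bigr)\xi\sqrt t\,\bigr],
\end{equation}
with an absolute constant $c_1>0$. Fix $\delta<1/(8\pi)$ with $6c_1\delta<\eta/4$. Choose $\eps_1>0$ such that, for $\eps\le\eps_1$, Theorems~\ref{theo-normal}, \ref{theo-excess} and~\ref{theo-order} hold with this $\delta$, and the error in~\eqref{number-final} is smaller than $\eta/4$ for $d=-\delta$ and $d=6\delta$. From now on, $\mu_0$ is the chemical potential that gives mean particle number $N$.

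\smallskip\noindent\emph{Low temperatures.} Let $t\le1-(\CG+\eta)\xi$. For small $\xi$ we have $\eps\le\eps_1$ and
\[
 t^{-3}>1+3(\CG+\eta/2)\xi\sqrt t .
\]
By~\eqref{dictionary}, \eqref{number-final} and monotonicity of the particle number, $\mu_0\ge g(2\rho_c+6\delta)$ for large $N$.

Also $\mu_0$ stays bounded as $N\to\infty$. Indeed, at a large fixed chemical potential $\bar\mu$, the shell $\cD$ has volume at least $c\eps\sqrt{\bar\mu}\,L^3$. By Theorem~\ref{theo-excess}, the mean particle number there exceeds $\zeta(3)t^{-3}L^3$ once $\bar\mu$ is large enough. So $\mu_0\le\bar\mu$, and Theorem~\ref{theo-order} proves (ii).

\smallskip\noindent\emph{Higher temperatures with $\eps\le\eps_1$.} For small $\xi$, the inequality
\[
 t^{-3}<1+3(\CG-\eta/2)\xi\sqrt t
\]
holds at $t=1-(\CG-\eta)\xi$. It then holds for all larger $t$, since the left side decreases and the right side increases. Thus $\mu_0\le g(2\rho_c-\delta)$ for large $N$, and Theorem~\ref{theo-normal} gives (i).

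\smallskip\noindent\emph{Temperatures with $\eps>\eps_1$.} Consider the state with fugacity $z=c_2\eps^{-3}\le1/2$, where $c_2$ is small depending on $\eps_1$. In this state $\gamma\le\sum_jz^jG_j\le C$, so the legs have intensity at most $Cz\Lambda$. A given loop of length one and diameter at most one comes within the range of $U$ of another leg with probability at most $Cz(1+\eps)^3\le1/2$. By~\eqref{mecke}, such loops in $\{|x|\le L\}$ already give $\EE|X|\ge c\eps^{-3}L^3$.

By~\eqref{dictionary}, $N=C\xi^6\eps^{-6}L^3$. This is smaller when $\xi$ is small, uniformly in $\eps>\eps_1$. Hence $e^{\mu_0}\le1/2$ and $\gamma(x,y)\le\sum_j2^{-j}G_j(x-y)$, which decays exponentially. This completes the proof of (i).

By Schur's test, (i) implies that $\|\gamma_{N,T}\|$ is bounded in $N$. Together with (ii), this proves~\eqref{main-limit}.
\end{proof}

\end{document}
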